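# Parabolic Anderson model with a finite number of moving catalysts: Griffiths singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a reactant that diffuses on $\mathbb Z^d$ and reproduces, at integer times, wherever it meets one of $n$ independent simple random walks of rate $2d\rho$. Where its quenched Lyapunov exponent is positive, it is analytic in $\rho$ and infinitely differentiable in the coupling constant. We prove that, for every $\rho$ outside a set of Hausdorff dimension zero, it is nevertheless *nowhere analytic* in the coupling constant or in the diffusion constant. This holds for all parameter values when $d=1,2$, and throughout an explicit region when $d\ge3$.

The same method addresses the problem of Griffiths singularities in the disordered pinning model. For charges with finitely many values, again up to an exceptional set of dimension zero, the free energy is singular at every point of the Griffiths interval and nowhere else. For Gaussian charges it is analytic in the whole localized phase.

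## 1 Introduction

### 1.1 Model

The parabolic Anderson model (PAM) with $n$ moving catalysts, studied by Castell, Gün and Maillard [5], is

$$\partial_tu=\kappa\Delta u+\gamma\xi u,\qquad u(\cdot,0)\equiv1,\qquad \xi(x,t)=\sum_{k=1}^n\delta_x\big(Y_k^\rho(t)\big).\tag{1.1}$$

Here $\gamma,\kappa,\rho>0$, $\Delta$ is the nearest-neighbor Laplacian on $\mathbb Z^d$, and the $Y^\rho_k$ are independent walks with generator $\rho\Delta$ started at the origin. The function $u$ is the mean density of a population of reactants, given the paths of the catalysts.

In this paper both species move as in (1.1), but reproduction takes place at integer times:

$$u(x,t)=e^{\gamma\xi(x,t)}\big[e^{\kappa\Delta}u(\cdot,t-1)\big](x),\qquad t\in\mathbb N,\qquad u(\cdot,0)\equiv1.\tag{1.2}$$

This is the Trotter scheme for (1.1). Changing the mesh only rescales $(\gamma,\kappa,\rho)$, so every positive mesh is covered. We write $\mathbb E$ for expectation over the environment, $X^\kappa$ for the walk with generator $\kappa\Delta$, and $p_t(x)$ for its transition kernel.

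### 1.2 Lyapunov exponents and Griffiths singularities

The solution of (1.2) is

$$u(x,t)=\mathrm E_x\exp\Big[\gamma\sum_{j=0}^{t-1}\xi\big(X^\kappa(j),t-j\big)\Big].$$

The growth rates of its integer moments are governed by fixed many-particle operators. We study the *quenched* Lyapunov exponent

$$\lambda_0(\gamma,\kappa,\rho)=\lim_{t\to\infty}\frac1t\log u(0,t),\tag{1.3}$$

which has no such description.

When $\lambda_0>0$, the reactant follows a catalyst. A catalyst has rare, arbitrarily long stretches in which following it and abandoning it are about equally profitable. Each such stretch is a finite system close to a phase transition of its own. Non-analyticities that rare regions of this kind create away from the true critical point are called *Griffiths singularities* [14].

The standard setting for this question is the *disordered pinning model*, which describes an immobile catalyst of fluctuating strength. Let $\chi$ be a strictly positive probability on $\mathbb N$ with $\log\chi(\ell)=o(\ell)$, and let $(\omega_i)$ be i.i.d. real *charges* with $\mathbb Ee^{\varepsilon|\omega_1|}<\infty$ for some $\varepsilon>0$. The free energy is

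$$F(h)=\lim_{N\to\infty}\frac1N\,\mathbb E\log\sum_{0=t_0<\dots<t_m=N}\ \prod_{k=1}^m\chi(t_k-t_{k-1})\,e^{h+\omega_{t_k}}.\tag{1.4}$$

It vanishes for $h\le h_c$ and is positive in the *localized phase* $h>h_c$.

### 1.3 Literature

The moments of (1.1) were analyzed by Gärtner and Heydenreich [7] for $n=1$, and in [5] for general $n$. Gärtner and den Hollander [8, Section 1.6] asked how the quenched exponent of a catalytic PAM depends on the parameters; see [9] for infinite systems of catalysts. With one catalyst, the quenched problem is the *random walk pinning model*, which has been studied in discrete and in continuous time. Work on it has concentrated on the critical point and the behavior near it: see Birkner and Sun [3, 4], Berger and Toninelli [2], and Berger and Lacoin [1].

For (1.4), Giacomin and Toninelli [12] proved that $F$ is infinitely differentiable in the localized phase. Giacomin and Zamparo [13] improved this to the Gevrey class of order 3. Giacomin, Legrand and Zamparo [11] recently obtained smoothness for correlated Gaussian charges.

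Griffiths singularities in pinning were predicted by Kafri and Mukamel [15]. Giacomin and Greenblatt [10] established them for a reduced model, whose free energy is a weighted sum over independent homogeneous pieces. To our knowledge, the question has remained open for the model (1.4) itself.

### 1.4 Main results

Put $G^\kappa=\sum_{j\ge1}p_j(0)$, which is infinite if and only if $d\le2$. Our first theorem is proved in Section 2.

**Theorem 1.1 (Existence and regularity).** *Let $d,n\ge1$.*

*(i) The limit (1.3) exists almost surely. It is deterministic, non-negative and independent of $n$. It is positive if*

$$(e^\gamma-1)\,G^\kappa>e^{2d\rho/\kappa}.\tag{1.5}$$

*(ii) On the open set $\{\lambda_0>0\}$, $\lambda_0$ is real analytic in $\rho$ and infinitely differentiable in $\gamma$. Locally uniformly, $|\partial_\gamma^k\lambda_0|\le C^{k+1}(k!)^2$.*

A subset of $\mathbb C$ is *polar* if it has logarithmic capacity zero. Polar sets have Hausdorff dimension zero, and countable unions of Borel polar sets are polar. Define

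$$\mathcal L(\rho)=\big\{(\gamma,\kappa)\colon\ \lambda_0(\gamma,\kappa,\rho')>0\text{ for all }\rho'\in(0,\rho]\big\}.$$

This set contains every pair satisfying (1.5). The next theorem is proved in Section 3.

**Theorem 1.2 (Griffiths singularities).** *Let $d,n\ge1$.*

*(i) Fix $\kappa$. For all $\rho$ outside a polar set, $\gamma\mapsto\lambda_0(\gamma,\kappa,\rho)$ is analytic at no point $\gamma$ with $(\gamma,\kappa)\in\mathcal L(\rho)$.*

*(ii) Fix $\gamma$. For all $\rho$ outside a polar set, $\kappa\mapsto\lambda_0(\gamma,\kappa,\rho)$ is analytic at no point $\kappa$ with $(\gamma,\kappa)\in\mathcal L(\rho)$.*

In particular, for $d=1,2$ and such $\rho$, the map $\gamma\mapsto\lambda_0$ is smooth and nowhere analytic on $(0,\infty)$.

The last two theorems concern (1.4) and are proved in Section 4. Up to a shift of $h$, every non-degenerate law with finite support has the form used in the first one.

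**Theorem 1.3 (Finitely many charges).** *Let $\nu$ be a probability with finite support in $(-\infty,0)$, and let $-\beta=\min\operatorname{supp}\nu$. Let the charges have law $(1-r)\delta_0+r\nu$ with $r\in(0,1)$. Then $0\le h_c<\beta$. For all $r$ outside a polar set, the set of points at which $F$ is not analytic is exactly $[h_c,\beta]$.*

**Theorem 1.4 (Regularity of the pinning free energy).**

*(i) For every charge law as in Section 1.2, $|F^{(k)}|\le C^{k+1}(k!)^2$ locally uniformly on $(h_c,\infty)$.*

*(ii) For centered Gaussian charges of variance $\beta^2$, $F$ is jointly real analytic in $(h,\beta)$ on $\{\beta>0,\ F>0\}$.*

### 1.5 Discussion

Rare stretches produce zeros of partition functions arbitrarily close to the real axis. That alone proves nothing, because the contributions of different zeros can cancel. For example, the uniform measure on a disc tangent to the real axis has an analytic potential on that axis. Theorem 1.4(ii) shows that rare stretches can indeed leave no singularity. Griffiths [14] had the Lee–Yang circle theorem at his disposal, and we know of no substitute here.

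We exclude cancellation by using the law of the disorder as a second complex variable. Analyticity in $\gamma$ for a non-polar set of $\rho$ propagates to joint analyticity near $\rho=0$. All Taylor coefficients in $\rho$ are then holomorphic in one common disc. At the *lowest* order in $\rho$ at which a zero enters this disc, all residues have the same sign, and this gives a contradiction.

Several ingredients are borrowed:

- Lemma 2.3 adapts the two-replica estimate of [12].
- Continuation in the probabilities follows an idea of Peres [17]. Complex Gaussian densities were used for the density of states in [6].
- Step 1 of Proposition 3.1 is the Bernstein–Siciak argument for separately analytic functions [19].

The results have three limitations. We do not remove the exceptional polar sets. For $d\ge3$ we do not prove that $\mathcal L(\rho)$ is the entire region $\{\lambda_0>0\}$, which would follow from monotonicity of $\lambda_0$ in $\rho$. Finally, the proof needs a discrete environment, so it does not decide analyticity in $\gamma$ for (1.1), where the jump times of the catalysts are averaged continuously.

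**Conjecture 1.5 (No exceptions).** *The exceptional sets in Theorems 1.2 and 1.3 are empty, and $\mathcal L(\rho)$ equals $\{(\gamma,\kappa)\colon\lambda_0(\gamma,\kappa,\rho)>0\}$.*

## 2 Proof of Theorem 1.1

We need two random walk estimates, which are proved in the appendix.

**Lemma 2.1.** *(i) $p_t(0)\,e^{-|x|^2/\kappa t}\le p_t(x)\le p_t(0)$ for all $t>0$ and $x\in\mathbb Z^d$.*

*(ii) Let $\Lambda>1$, and define $\alpha>0$ by $2\kappa(\cosh\alpha-1)=\log\Lambda$. Then*

$$\lim_{N\to\infty}\frac1N\log\sum_{j\ge1}j\Lambda^{-j}p_j(Ne_1)=-\alpha.$$

**Step 1: Renewal representation.** We treat (1.2) with $n=1$ and (1.4) together. Let $\mathcal A$ be an alphabet and $v_0$ a unit vector in a complex Banach space. Each letter $a$ carries an operator $Q_a$ and a linear functional $f_a$. Put

$$M_a=Q_a+v_0\otimes f_a,\qquad\text{where }(v\otimes f)v'=f(v')v.$$

For a word $w=a_1\cdots a_\ell$, let $M_w=M_{a_\ell}\cdots M_{a_1}$ and

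$$K(w)=f_{a_\ell}(Q_{a_{\ell-1}}\cdots Q_{a_1}v_0),\qquad Z(w)=f_{a_\ell}(M_{a_{\ell-1}}\cdots M_{a_1}v_0),\qquad Z(\emptyset)=1.$$

For a sequence of letters $\omega$, let $K_{i,j}$ and $Z_{i,j}$ be the values at $\omega_{i+1}\cdots\omega_j$. Expanding the product gives

$$Z_{i,j}=\sum_{i=t_0<\dots<t_m=j}\ \prod_{k=1}^mK_{t_{k-1},t_k}.\tag{2.1}$$

The environment $\omega$ is i.i.d. We assume that there are $\sigma\colon\mathcal A\to[1,\infty)$ and $\varepsilon_0>0$ such that, with $\sigma(w)=\sum_i\sigma(a_i)$,

$$\|Q_a\|\le1,\quad\|f_a\|\le e^{\sigma(a)},\quad K(w)\ge e^{-\sigma(w)},\quad\mathbb Ee^{\varepsilon_0\sigma(\omega_1)}<\infty,\quad\mathbb E\log K_{0,\ell}=o(\ell).\tag{2.2}$$

The terms of (2.1) then define a probability law for the *contact set* $\tau=\{t_0,\dots,t_m\}$. Moreover,

$$Z_{i,k}\ge Z_{i,j}Z_{j,k},\qquad|\log Z(w)|\le2\sigma(w),\qquad\|M_w\|\le e^{2\sigma(w)}.\tag{2.3}$$

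*The moving catalyst.* A letter $a$ is the finite string of jumps made by the catalyst in one unit of time. Let $|a|$ be the number of jumps, $\bar a$ their sum, and $o$ the empty string. On $\ell^\infty(\mathbb Z^d)$ take $v_0=\delta_0$, $P=e^{\kappa\Delta}$ and

$$Q_av(x)=Pv(x+\bar a),\qquad f_a(v)=(e^\gamma-1)\,Q_av(0).$$

Then $M_a$ is one step of (1.2) seen from the catalyst, and

$$K(w)=(e^\gamma-1)\,p_\ell(\bar a_1+\dots+\bar a_\ell).$$

We have $p_1(\bar a)\ge e^{-2d\kappa}\kappa^{|a|}/|a|!$. Hence (2.2) holds with $\sigma(a)=C(1+|a|)+\log|a|!$ and $\varepsilon_0=1/2$. Its last condition follows from Lemma 2.1(i), which gives

$$\log p_\ell(0)\ \ge\ \mathbb E\log p_\ell(Y^\rho(\ell))\ \ge\ \log p_\ell(0)-2d\rho/\kappa.\tag{2.4}$$

*The pinning model.* A letter is a charge. On $\ell^\infty(\mathbb N_0)$ take $v_0=\delta_0$, let $Q_a$ be the right shift, and put

$$f_a(v)=e^{h+a}\sum_{j\ge0}\chi(j+1)v(j).$$

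Then $K(w)=e^{h+a_\ell}\chi(\ell)$, and $\sigma(a)$ can be taken to be a constant plus the modulus of the charge.

We write $s$ for the parameter under study, which is $\gamma$, $\kappa$ or $h$. The operators $M_a$ are entire in $s$. The bounds in (2.2) are uniform on compact sets of real parameters.

For the catalyst, and in the setting of Theorem 1.3, the letters have law

$$\pi_\rho(a)=\nu(a)\,\rho^{|a|}/\Xi(\rho).\tag{2.5}$$

Here $\nu>0$ and $\nu(o)=1$. The *size* $|a|\in\mathbb N_0$ vanishes only for $a=o$, and there are finitely many letters of each size.

- For the catalyst, $\nu(a)=1/|a|!$ and $\Xi(\rho)=e^{2d\rho}$.
- For Theorem 1.3, $o$ is the charge $0$, all other charges have size $1$, $\rho=r/(1-r)$ and $\Xi(\rho)=1+\rho$.

In both cases $Z(w)\le Z(o^\ell)$ for words $w$ of length $\ell$. We put $|w|=\sum_i|a_i|$ and $\nu(w)=\prod_i\nu(a_i)$.

**Step 2: Existence.** Let $F=\sup_N\frac1N\mathbb E\log Z_{0,N}$.

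**Lemma 2.2.** *$F$ is the almost sure and $L^1$ limit of $\frac1N\log Z_{0,N}$, and the $L^1$ limit of $\frac1N\log(1+\|M_{\omega_1\cdots\omega_N}\|)$. It is non-negative and lower semicontinuous in the parameters. It is positive if $\sum_\ell\exp\mathbb E\log K_{0,\ell}>1$.*

*Proof.* By (2.3), Kingman's theorem applies to $\log Z_{i,j}$, both forward and backward in time. Since $Z\ge K$, we have $F\ge0$. A supremum of continuous functions is lower semicontinuous.

Split the expansion of $M_w$ at the first and the last rank-one factor. This gives

$$\|M_{\omega_1\cdots\omega_N}\|\le1+\sum_{1\le i\le j\le N}e^{\sigma(\omega_i)}Z_{i,j}.$$

Now $Z_{i,j}\le Z_{0,N}/(Z_{0,i}Z_{j,N})$. The logarithm of this bound is $F(j-i)+o(N)$ in probability, uniformly in $i,j$. Also $\max_{i\le N}\sigma(\omega_i)=o(N)$. Conversely, $Z_{0,N+1}\le e^{\sigma(\omega_{N+1})}\|M_{\omega_1\cdots\omega_N}\|$. Uniform integrability follows from (2.3), so the second limit holds.

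Finally, $\log Z_{0,N}$ is convex in the variables $\log K_{i,j}$. By Jensen's inequality, $\exp\mathbb E\log Z_{0,N}$ dominates the homogeneous partition function with weights $\exp\mathbb E\log K_{0,\ell}$. The latter grows exponentially when these weights sum to more than $1$. ∎

*Proof of Theorem 1.1(i).* By Lemma 2.2 and (2.4), it suffices to show that $\lambda_0=F$.

For the lower bound, keep only the first catalyst and let $t'=t-\lfloor t^{2/3}\rfloor$. Then

$$u(0,t)\ge Z_{0,t'}\;p_{t-t'}(Y_1^\rho(t')).$$

The last factor is $e^{-o(t)}$ almost surely, by Lemma 2.1(i) and the law of the iterated logarithm.

For the upper bound, cut time into blocks of length $T$. Let $B_i$ be the evolution operator of (1.2) on $\ell^\infty$ over the $i$-th block, and $B_i^{(k)}$ the same operator with only the $k$-th catalyst. Choose $R$ so that the range of $X^\kappa$ on $[0,T]$ has diameter at least $R$ with probability at most $e^{-\gamma nT}$.

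Suppose that during block $i$ the ranges of the catalysts are at mutual distance at least $R$. A reactant path of diameter less than $R$ then meets at most one catalyst, so

$$\|B_i\|\le1+\sum_k\|B_i^{(k)}\|.$$

The remaining blocks have density zero almost surely, because the differences $Y^\rho_k-Y^\rho_{k'}$ are null recurrent or transient. On those blocks $\|B_i\|\le e^{\gamma nT}$. By the law of large numbers,

$$\limsup_{t\to\infty}\frac1t\log u(0,t)\le\frac1T\,\mathbb E\log\Big(1+\sum_k\|B_1^{(k)}\|\Big).$$

The right-hand side tends to $F$ as $T\to\infty$, by Lemma 2.2. ∎

**Step 3: The constant environment.** Assume (2.5), and let $s_0$ be a real parameter at which $F>0$ for $\rho=0$. For $|\zeta|>1$ put

$$R_\zeta=(\zeta-Q_o)^{-1},\qquad\widehat K(\zeta)=f_o(R_\zeta v_0)=\sum_{\ell\ge1}K(o^\ell)\zeta^{-\ell}.$$

Since $Z(o^\ell)$ grows exponentially, the equation $\widehat K=1$ has a root $\Lambda>1$. All coefficients of $\widehat K$ are positive, so this root is simple and is the only one of modulus at least $\Lambda$. The identity

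$$(\zeta-M_o)^{-1}=R_\zeta+\frac{R_\zeta v_0\otimes f_oR_\zeta}{1-\widehat K(\zeta)}\tag{2.6}$$

shows that $\Lambda$ is an algebraically simple eigenvalue of $M_o$, and that the rest of the spectrum lies in a smaller disc. Its spectral projection $\Pi$ satisfies $f_o(\Pi v_0)>0$.

By analytic perturbation theory [16], $\Lambda$ and $\Pi$ extend holomorphically to a complex disc around $s_0$. On that disc,

$$\|\Lambda^{-m}M_o^m-\Pi\|\le C\vartheta^m\qquad\text{for some }\vartheta<1.\tag{2.7}$$

For a word $w$ of length $\ell$, define the holomorphic function $D(w)=D(w;s)$ by

$$\Lambda^{-\ell}\,\Pi M_w\Pi=D(w)\,\Pi.$$

It satisfies $D(\emptyset)=1$ and $D(ow)=D(wo)=D(w)$. For real $s$, (2.7) gives

$$D(w)=\lim_{m\to\infty}\frac{Z(o^mwo^m)}{Z(o^{2m+\ell})},\qquad c\,Z(w)\le\Lambda^\ell D(w)\le C\|M_w\|,\tag{2.8}$$

where the lower bound uses (2.3). Hence $|\log D(w)|\le C\sigma(w)$. By Lemma 2.2, for every i.i.d. law satisfying (2.2),

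$$\lim_{N\to\infty}\frac1N\mathbb E\log D(\omega_1\cdots\omega_N)=F-\log\Lambda.\tag{2.9}$$

**Step 4: Loss of memory.** In this step the parameters range over a compact set on which $F>0$, and all constants are uniform on that set. Statements involving $o$ or $D$ refer to the case (2.5), in which the constant environment is then localized as well.

An *extension* of $\omega_2\cdots\omega_{\ell-1}$ is a word $o^m\omega_i\cdots\omega_jo^{m'}$ with $i\in\{1,2\}$, $j\in\{\ell-1,\ell\}$ and $m,m'\ge0$. We index it so that $\omega_k$ keeps the index $k$.

**Lemma 2.3.** *Given $\omega$, sample independent contact sets $\tau,\tau'$ in two extensions. Let $q$ be the probability that they have no common point in $[1,\ell-1]$. Then $\mathbb Eq\le Ce^{-c\ell}$, uniformly in the extensions.*

*Proof.* By compactness and superadditivity, there is $L_0$ such that $\mathbb E\log Z_{0,L_0}$ is uniformly positive. By (2.2) and (2.3), $\mathbb EZ_{0,L_0}^{-\varepsilon}\le1-c$ for some $\varepsilon\le\min(\varepsilon_0,1)$. The same holds in the constant environment.

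An interval of an extension consists of at most three constant or i.i.d. pieces. Cutting these into blocks of length $L_0$ gives $\mathbb EZ_{i,j}^{-\varepsilon}\le Ce^{-c(j-i)}$. Since $K_{i,j}\le Z_{i,j}$, the Cauchy–Schwarz inequality yields

$$\mathbb E\frac{K_{i,j}}{Z_{i,j}}\le\big(\mathbb EK_{i,j}^\varepsilon\big)^{1/2}\big(\mathbb EZ_{i,j}^{-\varepsilon}\big)^{1/2}\le Ce^{-c_1(j-i)}.\tag{2.10}$$

A *gap* is an open interval between consecutive points of $\tau$. By (2.3), given disjoint intervals are all gaps with probability at most the product of their ratios $K_{i,j}/Z_{i,j}$. These ratios are independent.

Let $\Gamma$ be the total length of the gaps longer than $L$ that meet $(0,\ell)$. At most one of them has a negative left endpoint. Summing over the possible families of gaps, we get

$$\mathbb E\,\mathrm P(\Gamma\ge\ell/16)\le Ce^{-c_1\ell/32}\Big(1+\sum_{k>L}Ce^{-c_1k/2}\Big)^\ell.$$

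Fix $L$ so large that this decays exponentially in $\ell$.

We may assume $\ell\ge2L+2$. Let $J=\lfloor\ell/(2L+2)\rfloor$, and consider the centers $x_j=(2j-1)(L+1)$ for $1\le j\le J$. Call $x_j$ *accessible* for $\tau$ if $\tau$ meets both $[x_j-L,x_j-1]$ and $[x_j+1,x_j+L]$. Each inaccessible center contributes at least $L+1$ to $\Gamma$. So if $\Gamma<\ell/16$, at most $J/4$ centers are inaccessible.

Call $x_j$ *tame* if $\sigma(\omega_{x_j-L+1}\cdots\omega_{x_j+L})\le R$, with $R$ chosen so that this has probability at least $7/8$. By Hoeffding's inequality, at most $J/4$ centers fail to be tame, except with probability $e^{-J/32}$.

Outside events of exponentially small probability, at least $J/4$ centers are therefore tame and accessible for both $\tau$ and $\tau'$. Condition on both sets away from the centers. The occupation variables of accessible centers are then independent. If $i<x_j<i'$ are the neighboring points of $\tau$, the odds that $x_j\in\tau$ are

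$$K_{i,x_j}K_{x_j,i'}/K_{i,i'},$$

which is at least $e^{-2R}$ for a tame center. Each of the $J/4$ centers is thus a common point independently, with probability at least $(1+e^{2R})^{-2}$. ∎

For $H\in\{Z,D\}$, letters $a,b$ and a possibly empty word $w$, define

$$g_H(a)=\log H(a),\qquad g_H(awb)=\log\frac{H(awb)\,H(w)}{H(aw)\,H(wb)}.$$

By telescoping,

$$\log H(a_1\cdots a_N)=\sum_{1\le i\le j\le N}g_H(a_i\cdots a_j).\tag{2.11}$$

**Proposition 2.4.** *For $H\in\{Z,D\}$ we have $\mathbb E\,g_H(\omega_1\cdots\omega_\ell)^2\le Ce^{-c\ell}$. Moreover,*

$$F=\sum_{\ell\ge1}\mathbb E\,g_Z(\omega_1\cdots\omega_\ell)=\log\Lambda+\sum_{\ell\ge1}\mathbb E\,g_D(\omega_1\cdots\omega_\ell).\tag{2.12}$$

*Proof.* Let $w=\omega_2\cdots\omega_{\ell-1}$, and let $xwy$ and $x'wy'$ be two extensions. If two contact sets share a point in $[1,\ell-1]$, exchange their parts after the first such point. This is a weight-preserving bijection, so

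$$Z(xwy)\,Z(x'wy')\,(1-q_1)=Z(xwy')\,Z(x'wy)\,(1-q_2),\tag{2.13}$$

where $q_1,q_2$ are the corresponding probabilities of Lemma 2.3.

For $H=Z$, take $x=\omega_1$, $y=\omega_\ell$ and $x'=y'=\emptyset$, and put $q=q_1+q_2$. For $H=D$, take $x=o^m\omega_1$, $y=\omega_\ell o^m$ and $x'=y'=o^{m+1}$. Let $m\to\infty$, use (2.8), and put $q=\liminf_m(q_1+q_2)$.

In both cases $\mathbb Eq\le Ce^{-c\ell}$, by Lemma 2.3 and Fatou's lemma. If $q\le1/2$, then $|g_H|\le2q$. In any case $|g_H|\le C\sigma(\omega_1\cdots\omega_\ell)$. Hence

$$|g_H|\le Cq\,\sigma(\omega_1\cdots\omega_\ell),$$

and the Cauchy–Schwarz inequality gives the first claim. For (2.12), take expectations in (2.11), divide by $N$, and use Lemma 2.2 and (2.9). ∎

**Step 5: Proof of Theorem 1.1(ii).** Assume (2.5). For real $s$ and complex $\rho$, set

$$G_\ell^H(s,\rho)=\Xi(\rho)^{-\ell}\sum_{w\in\mathcal A^\ell}\nu(w)\,\rho^{|w|}\,g_H(w;s).$$

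This is holomorphic in $\rho$ where $\Xi\neq0$. For $\rho\ge0$ it is the $\ell$-th term in (2.12). Writing $\mathbb E_{|\rho|}$ for expectation under $\pi_{|\rho|}$, we have

$$|G^H_\ell(s,\rho)|\le\Big(\frac{\Xi(|\rho|)}{|\Xi(\rho)|}\Big)^\ell\,\mathbb E_{|\rho|}\,|g_H(\omega_1\cdots\omega_\ell)|.\tag{2.14}$$

The ratio is close to $1$ near the positive real axis. By Proposition 2.4, the series (2.12) converges uniformly in a complex neighborhood of any $\rho$ at which $F>0$. This proves analyticity in $\rho$.

Now let $s=\gamma$ and $z=e^\gamma-1$. A partition function of length at most $\ell$ is a polynomial in $z$ of degree at most $\ell$, with non-negative coefficients.

Let $s$ lie within complex distance $c/\ell$ of a compact interval on which $F>0$, with $c$ so small that $|\arg z|\le1/(4\ell)$. Then

$$|\arg Z|\le\tfrac14,\qquad\tfrac12Z(|z|)\le|Z(z)|\le Z(|z|).$$

So $g_Z$ is holomorphic there, with $|\operatorname{Im}g_Z|\le1$ and $|g_Z|\le C\sigma(\omega_1\cdots\omega_\ell)$. The identity (2.13) persists, and $|q_i(z)|\le4q_i(|z|)$ because the numerator of $q_i$ also has non-negative coefficients.

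As in Proposition 2.4, it follows that $\mathbb E|g_Z(\omega_1\cdots\omega_\ell)|\le Ce^{-c\ell}$ for these complex $s$. Cauchy's estimates give

$$|\partial_s^kF|\le C\,k!\sum_{\ell\geq1}(C\ell)^ke^{-c\ell}\le C_1^{k+1}(k!)^2.\qquad∎$$

## 3 Proof of Theorem 1.2

### 3.1 Analyticity excludes zeros

The following proposition is the core of the paper. It holds for both models in (2.5).

**Proposition 3.1.** *Let $I$ be a non-degenerate compact interval of values of $s$, and suppose that $F>0$ on $I\times[0,\rho_1]$. Then at least one of the following holds.*

*(a) The values $\rho\in[0,\rho_1)$ for which $F(\cdot,\rho)$ is analytic on $I$ lie in a polar set.*

*(b) The midpoint of $I$ is the center of a disc $\mathcal D\subset\mathbb C$ on which none of the functions $D(w;\cdot)$ vanishes.*

We use the Brelot–Cartan theorem and Hartogs' lemma in the following form [18, Section 3.4]. Let $u_k$ be subharmonic and uniformly bounded above on a domain, and let $u=\limsup u_k$. Then:

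- The upper semicontinuous regularization $u^*$ is subharmonic, and $u=u^*$ outside a Borel polar set.
- If $u\le A$ on an open set, then $\max(u_k,A)\to A$ locally uniformly there.

*Proof of Proposition 3.1.*

**Step 1: Propagation to $\rho=0$.** By (2.14) and Proposition 2.4, the function

$$\Phi(s,\rho)=\log\Lambda(s)+\sum_{\ell\ge1}G^D_\ell(s,\rho)$$

is defined on $I\times U$ for some connected open set $U\supset[0,\rho_1)$ in $\mathbb C$. The series converges uniformly. So $\Phi$ is bounded, continuous in $s$, holomorphic in $\rho$, and equal to $F$ for $\rho\in[0,\rho_1)$.

Let $b_k(\rho)$ be the $k$-th Chebyshev coefficient of $\Phi(\cdot,\rho)$ on $I$. The $b_k$ are holomorphic and uniformly bounded on $U$. Put

$$u_k=\max\Big(\frac1k\log|b_k|,\,-1\Big),\qquad u=\limsup_{k\to\infty}u_k\le0.$$

The Chebyshev coefficients of an analytic function decay exponentially. Hence $u(\rho)<0$ whenever $F(\cdot,\rho)$ is analytic on $I$.

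If $u^*(0)=0$, then $u^*\equiv0$ by the maximum principle. In that case $\{u<0\}$ is polar, and (a) holds.

Suppose instead that $u^*(0)<0$. By Hartogs' lemma, $|b_k(\rho)|\le Ce^{-\varepsilon k}$ for all $k$, uniformly for $\rho$ in a small disc around $0$. The Chebyshev series then converges uniformly on a complex neighborhood of $I$, for $\rho$ in that disc.

Write $\Phi(s,\rho)=\sum_kc_k(s)\rho^k$. We have shown that *all* the $c_k$ extend holomorphically to one neighborhood of $I$. Inside it, choose a disc $\mathcal D$ centered at the midpoint of $I$, such that $\mathcal D\cap\mathbb R\subset I$ and (2.7) holds on $\mathcal D$.

**Step 2: The Taylor coefficients.** Let $\theta_j(\ell)$ be the coefficient of $\rho^j$ in $\Xi(\rho)^{-\ell}$. Then $\theta_0=1$ and $\theta_j(\ell)=O(\ell^j)$. By uniform convergence, for $k\ge1$ and $s\in I$,

$$c_k(s)=\sum_{\ell\ge1}\ \sum_{w\in\mathcal A^\ell,\ |w|\le k}\nu(w)\,\theta_{k-|w|}(\ell)\,g_D(w;s).\tag{3.1}$$

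Call a non-empty word *reduced* if neither its first nor its last letter is $o$. Since $D(ow)=D(wo)=D(w)$, only reduced words contribute to (3.1). For a reduced word $w$,

$$g_D(w)=\log D(w)+\big(\text{terms }\pm\log D(w')\text{ with }|w'|<|w|\big).\tag{3.2}$$

If $x$ and $y$ have size at most $k$, each has at most $k$ letters other than $o$. So (2.7) gives, uniformly on $\mathcal D$,

$$|D(xo^my)-D(x)D(y)|\le C_k\vartheta^m.\tag{3.3}$$

**Step 3: Absence of cancellation.** We prove the following by induction on $k$.

$(\mathrm H_k)$ *On every compact subset of $\mathcal D$, the functions $|D(w;\cdot)|$ with $|w|\le k$ have a common positive lower bound.*

For $k=0$ we have $D(w)=1$. Assume $(\mathrm H_{k-1})$, and let $\mathcal D'$ be a smaller concentric disc.

A reduced word of size at most $k$ and length $\ell>k$ can be written $w=xo^my$, with $m\ge(\ell-k)/k$ and $|x|,|y|\le k-1$. Apply (3.3) and $(\mathrm H_{k-1})$ to the four words in the definition of $g_D(w)$. We obtain $\ell_0$ such that, for $\ell\ge\ell_0$ and on $\mathcal D'$,

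$$|D(w)|\ge\tfrac12|D(x)D(y)|,\qquad\big|e^{g_D(w)}-1\big|\le C_k\vartheta^{\ell/k}\le\tfrac12.\tag{3.4}$$

In particular, $g_D(w)$ extends holomorphically to $\mathcal D'$ and is $O(\vartheta^{\ell/k})$ there. There are only $O(\ell^k)$ words of length $\ell$ and size at most $k$. Hence the part of (3.1) with $\ell\ge\ell_0$ is holomorphic on $\mathcal D'$.

The remaining part of (3.1) is a finite sum. Differentiate it in $s$, and use (3.2) and $(\mathrm H_{k-1})$. This gives

$$c_k'(s)=\sum_{\substack{w\text{ reduced},\ |w|=k\\ \text{length}<\ell_0}}\nu(w)\,\frac{\partial_sD(w;s)}{D(w;s)}+\big(\text{a function holomorphic on }\mathcal D'\big).$$

The identity holds for real $s$, and therefore between meromorphic functions on $\mathcal D'$.

The left-hand side has no poles. On the right, a zero of $D(w;\cdot)$ contributes the residue $\nu(w)$ times its multiplicity, which is *positive*. So none of these finitely many functions vanishes in $\mathcal D'$. Together with the first bound in (3.4), and since $\mathcal D'$ is arbitrary, this proves $(\mathrm H_k)$. Thus (b) holds. ∎

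To contradict (b) we use a consequence of Harnack's theorem:

$(\ast)$ *If harmonic functions on $\mathcal D$ are uniformly bounded above and converge to a finite limit on $\mathcal D\cap\mathbb R$, then that limit is real analytic.*

### 3.2 Rare excursions of the catalyst

Let $s$ be $\gamma$ or $\kappa$, with the other one fixed. We show that alternative (b) never holds for the moving catalyst.

Let $a_N$ be the letter consisting of $N$ jumps in direction $e_1$, and $b_N$ the letter consisting of $N$ jumps in direction $-e_1$. For $\theta>0$ put

$$w_N=a_N\,o^m\,b_N,\qquad m=\lfloor\theta N\rfloor.$$

This word describes a catalyst that runs away, rests, and comes back.

Fix a real $s$ with $\Lambda>1$, and let $\alpha$ be as in Lemma 2.1(ii). Write $M_o=VP$, where $V$ is multiplication by $e^{\gamma\delta_0}$. By (2.6),

$$\Pi=\frac{\phi\otimes\psi}{\langle\psi,\phi\rangle},\qquad\phi=(\Lambda-P)^{-1}\delta_0,\qquad\psi=P\phi.$$

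Since $V\psi=\Lambda\phi$, every letter $a$ satisfies

$$\langle\psi,\phi\rangle\,D(a)=\langle\phi,Q_a\phi\rangle=\sum_{j\ge1}j\Lambda^{-j-1}p_j(\bar a).$$

By Lemma 2.1(ii), $D(a_N)=D(b_N)=e^{-\alpha N+o(N)}$.

On $\ell^2(\mathbb Z^d)$, the operator $M_o$ is similar to the non-negative self-adjoint operator $V^{1/2}PV^{1/2}$. Its only spectral value above $1$ is $\Lambda$, by (2.6) and the strict monotonicity of $\widehat K$ on $(1,\infty)$. Hence $M_o^m-\Lambda^m\Pi$ is bounded on $\ell^2$, uniformly in $m$. The operators $M_a$ are also uniformly bounded on $\ell^2$. Therefore

$$\Lambda^mD(w_N)=\Lambda^mD(a_N)D(b_N)+O(1).$$

The reactant may also ignore the excursion. By (2.8),

$$\Lambda^mD(w_N)\ge c\,K(w_N)\ge c'\,p_{m+2}(0)\ge c''m^{-d/2}.$$

Combining the last two displays gives

$$\lim_{N\to\infty}\frac1N\log D(w_N;s)=\big(\theta\log\Lambda-2\alpha\big)_+-\theta\log\Lambda.\tag{3.5}$$

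The set $\{s\colon\Lambda>1\}$ is an interval, because $\widehat K$ is monotone in both $\gamma$ and $\kappa$. On it, $2\alpha/\log\Lambda$ is positive and real analytic. This ratio tends to $0$ as $\gamma\to\infty$. It tends to $\infty$ as $\kappa\downarrow0$, since then $\Lambda\to e^\gamma$ and $\alpha\to\infty$. So it is not constant on any subinterval.

Suppose that (b) holds. Choose $\theta$ strictly between two values taken by $2\alpha/\log\Lambda$ on $\mathcal D\cap\mathbb R$. The positive part in (3.5) then vanishes on a subinterval without vanishing identically. Hence the limit (3.5) is not analytic.

On the other hand, the functions $\frac1N\log|D(w_N;\cdot)|$ are harmonic on $\mathcal D$ by (b). They are uniformly bounded above, by (2.7) and because $\|M_a\|$ is bounded on $\mathcal D$ uniformly in $a$. This contradicts $(\ast)$.

Thus (a) holds for every admissible pair $(I,\rho_1)$. Let $\mathcal N$ be the union of the resulting polar sets over all such pairs with rational $\rho_1$ and rational endpoints of $I$. Then $\mathcal N$ is polar.

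Suppose that $F(\cdot,\rho)$ is analytic at a point $s$ whose pair $(\gamma,\kappa)$ lies in $\mathcal L(\rho)$. We have $F(s,\cdot)>0$ on $[0,\rho]$, the endpoint $0$ being covered by $Z(w)\le Z(o^\ell)$. By lower semicontinuity and compactness, there are a rational interval $I\ni s$ and a rational $\rho_1>\rho$ such that $F>0$ on $I\times[0,\rho_1]$ and $F(\cdot,\rho)$ is analytic on $I$. So $\rho\in\mathcal N$. Since $\lambda_0=F$, both parts of Theorem 1.2 follow. ∎

## 4 Proof of Theorems 1.3–1.4

### 4.1 Proof of Theorem 1.3

For $h\le0$ we have $Z\le1$, so $h_c\ge0$. The last assertion of Lemma 2.2 gives $h_c\le-\mathbb E\omega_1\le r\beta<\beta$.

**Singularities in $[h_c,\beta]$.** Consider the auxiliary law $(1-t)\delta_0+t\delta_{-\beta}$ for $t\in[0,1]$. Let $F_t$ be its free energy and $h_c(t)$ its critical point. The function $h_c(t)$ is non-decreasing, with $h_c(0)=0$ and $h_c(1)=\beta$. We claim that it is continuous.

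Raising the charge at $i$ from $-\beta$ to $0$ multiplies $Z_{0,N}$ by

$$1+(e^\beta-1)\,\mathrm P^-(i\in\tau),$$

where $\mathrm P^-$ is the law with the lower charge at $i$. Also $\mathrm P^-(i\in\tau)\le\mathrm P(i\in\tau)$. Summing over $i$ gives

$$-\partial_t\,\mathbb E\log Z_{0,N}\le(e^\beta-1)\,\partial_h\,\mathbb E\log Z_{0,N}.$$

Hence $h_c(t+\delta)\le h_c(t)+(e^\beta-1)\delta$, which proves the claim.

Suppose that alternative (b) of Proposition 3.1 holds for an interval $I\subset(0,\beta)$. Choose $t$ such that $h_c(t)$ is the midpoint of $I$. Under the auxiliary law, the functions

$$\frac1N\,\mathbb E\log|D(\omega_1\cdots\omega_N;\cdot)|$$

are harmonic and uniformly bounded above on $\mathcal D$. By (2.9) and $(\ast)$, $F_t$ is analytic at $h_c(t)$. This is impossible, since $F_t$ vanishes to the left of that point and is positive to its right.

So alternative (a) always holds. Moreover, $F$ is non-increasing in $r$, by coupling. Therefore $h>h_c$ implies $F(h,\rho')>0$ for all $\rho'\in[0,\rho]$.

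The countable union argument of Section 3.2 now shows that, for $\rho$ outside a polar set, $F$ is analytic at no point of $(h_c,\beta)$. The set of singular points is closed, so it contains both endpoints. The Möbius map $\rho\mapsto r$ preserves polar sets.

**Analyticity outside $[h_c,\beta]$.** For $h<h_c$ we have $F=0$. Let $h_0>\beta$. At $h_0$, every $Z_{i,j}$ dominates the partition function with all charges equal to $-\beta$, which grows exponentially.

Thus (2.10) holds for each fixed environment, and all centers are tame if $R$ is large. The proof of Lemma 2.3 then gives $q_1,q_2\le Ce^{-c\ell}$ at $h_0$, for *all* words of length $\ell$.

Put $\delta=c/8$. Choose $\ell_0$ so large that

$$\sum_{\ell\ge\ell_0}12\,Ce^{-c\ell/2}\le\min(\delta/2,1).$$

Choose $\varepsilon\le\delta$ so small that, for complex $h$ with $|h-h_0|<\varepsilon$, the finitely many words $w$ of length less than $\ell_0$ satisfy

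$$Z(w;h)\ne0,\qquad|g_Z(w;h)-g_Z(w;h_0)|\le\delta/(2\ell_0).$$

We show by induction on $\ell\ge\ell_0$ that, for these $h$ and all words $w$ of length $\ell$,

$$Z(w;h)\neq0,\qquad|g_Z(w;h)|\le6Ce^{-c\ell/2}.\tag{4.1}$$

By (2.11) and the induction hypothesis, every word $v$ of length less than $\ell$ satisfies $|Z(v;h)|\ge e^{-\delta\ell}Z(v;h_0)$.

Write $w=avb$. By (2.13), $Z(avb)Z(v)-Z(av)Z(vb)$ is the difference of two sums over non-intersecting pairs of contact sets. At $h_0$, these sums total at most $3Ce^{-c\ell}Z(av)Z(vb)$. Moving to $h$ multiplies the modulus of each term by at most $e^{2\varepsilon\ell}$. Hence

$$\Big|\frac{Z(avb;h)\,Z(v;h)}{Z(av;h)\,Z(vb;h)}-1\Big|\le3Ce^{(2\varepsilon+2\delta-c)\ell}\le3Ce^{-c\ell/2},$$

which gives (4.1). The first series in (2.12) therefore converges uniformly for $|h-h_0|<\varepsilon$, and $F$ is analytic at $h_0$. ∎

### 4.2 Proof of Theorem 1.4

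**Proof of (i):** The second half of Step 5 in Section 2 uses only (2.2). It applies without change to $s=h$ and $z=e^h$.

**Proof of (ii):** Absorb $h$ into the letters. They are then Gaussian with mean $h$ and variance $\beta^2$, and $g_Z$ no longer depends on $(h,\beta)$.

Fix $(h_0,\beta_0)$ with $F>0$, and let $\mathbb E_0$ be the corresponding expectation. Let $\varphi_{h,\beta}$ be the Gaussian density divided by its value at the parameters $(h_0,\beta_0)$. As an element of $L^2$ for the reference law, $\varphi_{h,\beta}$ is holomorphic in complex $(h,\beta)$ near $(h_0,\beta_0)$, and its norm tends to $1$ there.

By Proposition 2.4 and the Cauchy–Schwarz inequality,

$$\mathbb E_0\Big|g_Z(\omega_1\cdots\omega_\ell)\prod_{i=1}^\ell\varphi_{h,\beta}(\omega_i)\Big|\le Ce^{-c\ell}\,\|\varphi_{h,\beta}\|_2^{\ell}.$$

Hence the series

$$\sum_{\ell\ge1}\mathbb E_0\Big[g_Z(\omega_1\cdots\omega_\ell)\prod_{i=1}^\ell\varphi_{h,\beta}(\omega_i)\Big]$$

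converges uniformly in a complex neighborhood of $(h_0,\beta_0)$, and its sum is holomorphic. For real parameters the sum equals $F$, by (2.11). ∎

## Appendix: Proof of Lemma 2.1

**Proof of (i):** The kernel is a product over coordinates, so we may take $d=1$. Then $p_t(x)=e^{-y}I_{|x|}(y)$, where $y=2\kappa t$ and $I_j$ is the modified Bessel function. We have

$$I_{j+1}\le I_j,\qquad I_{j-1}-I_{j+1}=(2j/y)\,I_j.$$

The first relation gives the upper bound. Together they give $I_{j-1}\le e^{2j/y}I_j$. For $x\ge0$ it follows that

$$I_0\le e^{x(x+1)/y}I_x\le e^{x^2/\kappa t}I_x.$$

**Proof of (ii):** For $0<\alpha'<\alpha$, the exponential Chebyshev inequality gives

$$p_j(Ne_1)\le e^{-\alpha'N}e^{2\kappa j(\cosh\alpha'-1)}.$$

Summing over $j$ and letting $\alpha'\uparrow\alpha$ yields the upper bound.

For the lower bound, write $p_j(Ne_1)=e^{-\alpha N}\Lambda^j\tilde p_j(Ne_1)$. Here $\tilde p$ is the kernel of the walk whose rates in the directions $\pm e_1$ are changed to $\kappa e^{\pm\alpha}$. For $j=\lfloor N/(2\kappa\sinh\alpha)\rfloor$, the mean of this walk is within $O(1)$ of $Ne_1$. The local central limit theorem then gives $\tilde p_j(Ne_1)\ge cN^{-d/2}$. ∎

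## References

1. Q. Berger, H. Lacoin, The random walk pinning model I, II. arXiv:2509.08789, arXiv:2509.08769.
2. Q. Berger, F.L. Toninelli, On the critical point of the random walk pinning model in dimension $d=3$. *Electron. J. Probab.* 15 (2010).
3. M. Birkner, R. Sun, Annealed vs quenched critical points for a random walk pinning model. *Ann. Inst. H. Poincaré Probab. Statist.* 46 (2010).
4. M. Birkner, R. Sun, Disorder relevance for the random walk pinning model in dimension 3. *Ann. Inst. H. Poincaré Probab. Statist.* 47 (2011).
5. F. Castell, O. Gün, G. Maillard, Parabolic Anderson model with a finite number of moving catalysts. arXiv:1010.4868.
6. F. Constantinescu, J. Fröhlich, T. Spencer, Analyticity of the density of states and replica method for random Schrödinger operators on a lattice. *J. Stat. Phys.* 34 (1984).
7. J. Gärtner, M. Heydenreich, Annealed asymptotics for the parabolic Anderson model with a moving catalyst. *Stochastic Process. Appl.* 116 (2006).
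8. J. Gärtner, F. den Hollander, Intermittency in a catalytic random medium. *Ann. Probab.* 34 (2006).
9. J. Gärtner, F. den Hollander, G. Maillard, Quenched Lyapunov exponent for the parabolic Anderson model in a dynamic random environment. arXiv:1011.0541.
10. G. Giacomin, R.L. Greenblatt, The zeros of the partition function of the pinning model. *Math. Phys. Anal. Geom.* 25 (2022).
11. G. Giacomin, A. Legrand, M. Zamparo, The localized phase of pinning models with correlated Gaussian disorder. arXiv:2604.01137.
12. G. Giacomin, F.L. Toninelli, The localized phase of disordered copolymers with adsorption. *ALEA* 1 (2006).
13. G. Giacomin, M. Zamparo, Concentration and fluctuation phenomena in the localized phase of the pinning model. Preprint (2024).
14. R.B. Griffiths, Nonanalytic behavior above the critical point in a random Ising ferromagnet. *Phys. Rev. Lett.* 23 (1969).
15. Y. Kafri, D. Mukamel, Griffiths singularities in unbinding of strongly disordered polymers. *Phys. Rev. Lett.* 91 (2003).
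16. T. Kato, *Perturbation Theory for Linear Operators*. Springer, 1966.
17. Y. Peres, Analytic dependence of Lyapunov exponents on transition probabilities. In: *Lyapunov Exponents*, Lecture Notes in Math. 1486, Springer, 1991.
18. T. Ransford, *Potential Theory in the Complex Plane*. Cambridge University Press, 1995.
19. J. Siciak, Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\mathbb C^n$. *Ann. Polon. Math.* 22 (1969).
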